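\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[enumerate,1]{label=\textup{(\arabic*)},leftmargin=2em}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\PSH}{PSH}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rea}{Re}
\newcommand{\ddc}{dd^c}
\newcommand{\db}{\bar\partial}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\WP}{\omega_{\rm WP}}

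\title[CscK metrics on Calabi--Yau fibrations]
{Existence and Gromov--Hausdorff collapse of constant scalar curvature
K\"ahler metrics on Calabi--Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:X\to Y$ be a fibration of a compact K\"ahler manifold over a normal
K\"ahler space, with $c_1(X)$ pulled back from $Y$ and with arbitrary
singular fibers. We prove that if a K\"ahler class on $Y$ has coercive
twisted Mabuchi energy, then the adiabatic classes over it contain unique
cscK metrics. As the fibers shrink, these metrics converge as currents and
in the Gromov--Hausdorff topology to a singular twisted cscK metric on $Y$.
The limit space is homeomorphic to $Y$. For the canonical class of the
canonical model, this convergence is the conjecture of Jian--Shi--Song
proved by Fong--Liu. Our proof uses neither a Ricci lower bound nor
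projectivity.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a connected compact K\"ahler manifold of dimension $n$, and let
$\beta$ be a K\"ahler form. If $K_X$ is semi-ample, the classes
$2\pi c_1(K_X)+\ep[\beta]$ with $\ep$ small carry constant scalar curvature
K\"ahler (cscK) metrics, by a theorem of Jian--Shi--Song \cite{JSS}. They
conjectured that these metrics collapse to the Song--Tian metric \cite{ST}
on the canonical model. Fong--Liu \cite{FL} recently settled this
conjecture. They used the estimates of Guo--Jian--Shi--Song \cite{GJSS} and
Sz\'ekelyhidi's theorem \cite{Sz} that the limit is an RCD space
homeomorphic to the canonical model. See \cite{LTZ} for the parallel result
on the K\"ahler--Ricci flow, and \cite{HO} for higher order estimates.

This is one instance of an older problem. Given a fibration $f:X\to Y$ and a
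K\"ahler form $\chi_Y$ on $Y$, do the adiabatic classes
$f^*[\chi_Y]+\ep[\beta]$ contain cscK metrics, and what is their limit? Fine
\cite{F04,F07} and Dervan--Sektnan \cite{DS} constructed such metrics by
perturbation when $f$ is a submersion. The fibrations that occur in
classification theory usually have singular fibers, and near these there is
in general no approximate solution to perturb. For Calabi--Yau fibrations
with singular fibers, existence was known near the canonical class
\cite{JSS}, for projective fibrations over a curve by Hattori \cite{Ha}, and
for birational $f$ by Boucksom--Jonsson--Trusiani \cite{BJT}. To our
knowledge, the Gromov--Hausdorff limit of a collapsing family of this kind
had been identified only near the canonical class \cite{FL} and for
Ricci-flat metrics \cite{Sz}. In both cases the limit is a twisted
K\"ahler--Einstein metric that is known in advance. Here we treat all
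Calabi--Yau fibrations and all K\"ahler classes on the base with coercive
twisted Mabuchi energy.

The setting is as follows. A \emph{Calabi--Yau fibration} is a surjective
holomorphic map $f:X\to Y$ with connected fibers onto a normal compact
K\"ahler space of dimension $m\ge1$, such that
\[
2\pi c_1(K_X)=f^*[\eta_Y]
\]
for a real $(1,1)$-form $\eta_Y$ on $Y$ with smooth local potentials. We do
not assume that $f$ is flat, and we allow $d=n-m=0$. Let $D$ be the union of
$Y_{\rm sing}$ and the critical values of $f$, and put
$Y^\circ=Y\setminus D$. Let $\Omega$ be the smooth probability measure on
$X$ with $\Ric(\Omega)=-f^*\eta_Y$, and put $\nu_0=f_*\Omega$. On $Y^\circ$
the Weil--Petersson form is $\WP=\Ric(\nu_0)+\eta_Y$.

Fix a K\"ahler form $\chi_Y$ with volume $V_Y=\int_Y\chi_Y^m$. For bounded
$u\in\PSH(Y,\chi_Y)$, put $\omega_u=\chi_Y+\ddc u$ and
$\MA_Y(u)=\omega_u^m/V_Y$. Let $\cH_Y$ be the set of those $u$ for which
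$\MA_Y(u)=e^{F_u}\nu_0$ with $F_u$ bounded. On $\cH_Y$ define
\begin{gather*}
E_Y(u)=\frac1{(m+1)V_Y}\sum_{k=0}^m\int_Yu\,\omega_u^k\wedge\chi_Y^{m-k},
\qquad J_Y(u)=E_Y(u)-\int_Yu\MA_Y(u),\\
E^\eta_Y(u)=\frac1{V_Y}\sum_{k=0}^{m-1}
 \int_Yu\,\eta_Y\wedge\omega_u^k\wedge\chi_Y^{m-1-k},
\qquad \Ent_Y(u)=\int_YF_u\MA_Y(u).
\end{gather*}
Thus $J_Y$ is Aubin's functional $I-J$. The \emph{twisted Mabuchi energy} is
\[
\cM_Y=\Ent_Y+E^\eta_Y+R_YE_Y,\qquad
R_Y=-m\,[\eta_Y]\cdot[\chi_Y]^{m-1}/V_Y .
\]
It is \emph{coercive} if $\cM_Y\ge\delta_YJ_Y-C_Y$ on $\cH_Y$ for some
constants $\delta_Y>0$ and $C_Y$. This condition does not involve $\beta$.
Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $f:X\to Y$ be a Calabi--Yau fibration, and let $\chi_Y$ be a K\"ahler
form for which $\cM_Y$ is coercive. Let $\beta$ be any K\"ahler form on $X$.
\begin{enumerate}
\item For all small $\ep>0$, the class $f^*[\chi_Y]+\ep[\beta]$ contains a
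unique cscK metric $\omega_\ep$.
\item $\cM_Y$ has a minimizer $u$, unique up to a constant. The current
$\omega_Y=\omega_u$ dominates a positive multiple of $\chi_Y$. On $Y^\circ$
it is smooth, and its scalar curvature satisfies
\begin{equation}\label{eq:twisted}
S(\omega_Y)-\tr_{\omega_Y}\WP=R_Y .
\end{equation}
\item As $\ep\to0$, $\omega_\ep\to f^*\omega_Y$ as currents. Over compact
subsets of $Y^\circ$, we have $\omega_\ep\ge(1-o(1))f^*\omega_Y$, and the
normalized volume forms converge uniformly to $e^{f^*F_u}\Omega$.
\item The length distance of $(Y^\circ,\omega_Y)$ extends to a distance
$d_Y$ on $Y$ that induces the topology of $Y$, and
\[
\sup_{x,x'\in X}\bigl|d_{\omega_\ep}(x,x')-d_Y(f(x),f(x'))\bigr|
\longrightarrow0 .
\]
In particular $(X,d_{\omega_\ep})\to(Y,d_Y)$ in the Gromov--Hausdorff
topology.
\end{enumerate}
\end{theorem}

We give two cases in which the hypothesis is explicit. Let $\delta(Y)$ be the
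supremum of the numbers $\gamma$ for which $\Ent_Y-\gamma J_Y$ is bounded
below. This is the analytic $\delta$-invariant of $(Y,\chi_Y,\nu_0)$.

\begin{corollary}\label{cor:KE}
Suppose that $\eta_Y=\lambda\chi_Y$, where $\lambda\ge0$ or, more generally,
$\lambda>-\delta(Y)$. Then the conclusions of Theorem~\ref{thm:main} hold,
and $\Ric(\omega_Y)=-\lambda\omega_Y+\WP$ on $Y^\circ$.
\end{corollary}

For $\lambda=1$ this contains the existence theorem of \cite{JSS} and the
Gromov--Hausdorff convergence of \cite{FL}. For $\lambda=0$ it contains the
convergence of collapsing Ricci-flat metrics in \cite{Sz}, now over any
K\"ahler base. For $\lambda=-1$ it gives the analogue of the Jian--Shi--Song
conjecture near a semi-ample \emph{anticanonical} class.

\begin{corollary}\label{cor:curve}
Suppose that $Y$ is a curve. Let $c$ be the least log canonical threshold of
a fiber of $f$, and put $\deg\eta_Y=\frac1{2\pi}\int_Y\eta_Y$. If
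$2c+\deg\eta_Y>0$, then the conclusions of Theorem~\ref{thm:main} hold.
\end{corollary}

This applies, for example, to every relatively minimal rational elliptic
surface whose fibers are reduced. In the projective case the existence
statement of Corollary~\ref{cor:curve} is Hattori's \cite{Ha}.

Some stability of the base is needed in Theorem~\ref{thm:main}. If cscK
metrics with uniformly bounded potentials exist along a sequence $\ep\to0$,
then $\cM_Y$ attains its infimum, by Lemmas~\ref{lem:Linfty}
and~\ref{lem:energy}. See \cite{DR,Ha} for algebraic obstructions. We do not
treat fibers with $c_1\ne0$, and we do not prove smooth convergence over
$Y^\circ$.

\medskip
\textbf{Main ideas of the proof.}
We run Chen's continuity path on $X$. Solutions of bounded energy satisfy
estimates independent of $\ep$, so they have limits on $Y$. Coercivity on $Y$
then prevents the path from ever reaching a certain fixed energy level. This
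gives existence. The estimates extend those of \cite{CC1,GJSS,FL} to a form
$\eta_Y$ of arbitrary sign.

Since the limit solves a fourth order equation on a singular space, its
uniqueness is not known beforehand. We prove a spectral gap for the
Lichnerowicz operator that is uniform in $\ep$. If the gap failed, almost
holomorphic vector fields on $X$ would produce a flow on $Y$ that contradicts
coercivity. The gap lets us run the perturbation argument of
Berman--Berndtsson \cite{BB} uniformly in $\ep$.

To compare distances we lift Lipschitz functions by a resolvent, an idea of
\cite{FL}. There the sharp Lipschitz constant comes from the RCD structure of
the base. We have no Ricci lower bound, and obtain the sharp constant on $X$
itself. The Ricci form is bounded up to a divergence, whose effect on the
resolvent disappears for large spectral parameter.

Finally, we separate points of the metric completion by holomorphic
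functions, as Donaldson--Sun do \cite{DSun}, but without tangent cones. At
every point of $Y$ we bound the Bergman kernel below by a negative power of
the level $k$, using only that the potential is bounded. Two points of the
completion over one point of $Y$ would force decay like $e^{-c\sqrt k}$. A
different route to such a homeomorphism, which assumes H\"older continuity of
the potential, is due to Guo--Song--Sturm \cite{GSS}.

\section{Basic facts}

We write $\ddc=\ii\partial\db$ and $\Delta=\tr\ddc$, where $\tr=\tr_\omega$
for the metric $\omega$ under discussion. Subscripts denote covariant
derivatives in a unitary frame, and repeated indices are summed. For real
functions, $\langle\nabla a,\nabla b\rangle=\Rea(a_ib_{\bar i})$. We normalize
the divergence by $\Delta=\dv\nabla$. We scale distances by a universal
factor so that $|\nabla a|$ is the local Lipschitz constant of $a$. Constants
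$C$ do not depend on $\ep\in(0,1]$.

Put $\chi=f^*\chi_Y$, $\eta=f^*\eta_Y$ and $\chi_\ep=\chi+\ep\beta$. Fix $A$
with $-A\chi\le\eta\le A\chi$. Let $V_F$ be the $\beta$-volume of a smooth
fiber. Since $\chi^{m+1}=0$,
\begin{equation}\label{eq:vol}
V_\ep:=\int_X\chi_\ep^n=\tbinom nd\ep^dV_FV_Y(1+O(\ep)),\qquad
\chi_\ep^n\le CV_\ep\Omega,\qquad \chi_Y^m\le C\nu_0 .
\end{equation}
Let $U\subset Y$ be open. A function that is holomorphic off a nowhere dense
analytic subset of $U$ and lies in $L^2(\nu_0)$ extends holomorphically to
$U$. Indeed, its pullback extends over $f^{-1}(U)$, and
$f_*\mathcal O_X=\mathcal O_Y$. Also
\begin{equation}\label{eq:WP}
\Ric(\nu_0)\ge-\eta_Y\quad\text{on }Y^\circ .
\end{equation}
To see this, write $\eta_Y=\ddc\rho$ locally. Then $e^{-\rho}\Omega$ is a flat
metric on $-K_X$, and its fiber integral $e^{-\rho}\nu_0$ has semipositive
curvature by \cite[Theorem 1.2]{Be}.

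For a smooth K\"ahler potential $\varphi$, normalized by $\sup\varphi=0$,
write
\[
\omega=\omega_\varphi=\chi_\ep+\ddc\varphi,\qquad
\mu=\MA_\ep(\varphi)=\omega^n/V_\ep=e^F\Omega .
\]
Then $\Ric(\omega)=-\eta-\ddc F$. The norms $\|\cdot\|_p$ refer to $\mu$.
Define $E_\ep,J_\ep,E_\ep^\eta,\Ent_\ep,R_\ep,\cM_\ep$ as in the introduction,
with $(X,\chi_\ep,\eta,\Omega)$ in place of $(Y,\chi_Y,\eta_Y,\nu_0)$. Then
$\cM_\ep$ is the Mabuchi energy, and $R_\ep\to R_Y$. We have $J_\ep\ge0$. By
Aubin's inequalities and \eqref{eq:vol}, $0\le-E_\ep\le nJ_\ep+C$. Since
$|E^\eta_\ep|\le-A(n+1)E_\ep$, it follows that
\begin{equation}\label{eq:MEnt}
|\cM_\ep-\Ent_\ep|\le C_0(1+J_\ep).
\end{equation}

Fix a smooth positive probability measure $\Omega'$ on $X$, and put
\[
K_\ep(\varphi)=\int_X\varphi\,\Omega'-E_\ep(\varphi),\qquad
K_Y(u)=\int_Xf^*u\,\Omega'-E_Y(u).
\]
Note that $K_\ep\ge-C$. For $t,s\ge0$ let
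$\cM_\ep^{t,s}=\cM_\ep+tJ_\ep+sK_\ep$. Its \emph{critical points} are the
smooth solutions of
\begin{equation}\label{eq:crit}
\Delta F=-\tr(\eta+t\chi_\ep)-R_\ep+tn+s\bigl(1-e^{-F}\Omega'/\Omega\bigr).
\end{equation}
For $t=s=0$ these are the cscK metrics. Write $|\cD w|^2=\sum|w_{ik}|^2$. The
linearization of \eqref{eq:crit} at a solution is a self-adjoint elliptic
operator with quadratic form
\begin{equation}\label{eq:hess}
Q(w)=\int_X|\cD w|^2d\mu+t\int_X(\chi_\ep)_{i\bar k}w_kw_{\bar i}\,d\mu
+s\int_X|\nabla w|^2\Omega' .
\end{equation}

We recall the results that we use. The first group concerns a fixed class.

\begin{theorem}[\cite{Ch,BB,CC1,CC2}]\label{thm:fixed}
Fix $\ep$.
\begin{enumerate}
\item Two smooth potentials are joined by a geodesic with bounded complex
Hessian. Along it $E_\ep$ is affine and $\cM_\ep,J_\ep,K_\ep$ are convex. If
it starts at a critical point of $\cM^{t,s}_\ep$, then $\cM^{t,s}_\ep$ is
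nondecreasing along it. In particular, critical points are minimizers.
\item A family of critical points with $t$, $s$ and $\|F\|_\infty$ bounded is
precompact in $C^\infty$.
\item If $\cM^{t,0}_\ep\ge J_\ep-C$, then $\cM_\ep^{t,0}$ has a critical
point.
\item A cscK metric for which $\cD w=0$ has only constant real solutions is
the only cscK metric in its class.
\end{enumerate}
\end{theorem}

For (2), note that the estimates of Chen--Cheng allow any bounded function in
place of the constant in the second cscK equation. The next group is uniform
in $\ep$.

\begin{theorem}\label{thm:uniform}\leavevmode
\begin{enumerate}
\item \textup{(Tian \cite{Ti})} There is $a_0\in(0,1)$ such that
$\int_Xe^{-a_0\varphi}\Omega\le C$ for all $\varphi\in\PSH(X,\chi+\beta)$
with $\sup\varphi=0$.
\item \textup{(\cite{DP,EGZ,GPT})} If $\|e^F\|_{L^2(\Omega)}\le B$, then
$\|\varphi\|_\infty\le C(B)$.
\item \textup{(Guo--Phong--Song--Sturm \cite{GPSS})} If $|F|\le B$, there are
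$q>1$, $N_0$ and $C$, independent of $\ep$, such that
\[
\|h\|_{2q}^2\le C(\|\nabla h\|_2^2+\|h\|_2^2),\qquad
\mu(B_\omega(x,r))\ge C^{-1}r^{N_0}\quad(0<r\le1),
\]
and $\operatorname{diam}(X,\omega)\le C$.
\end{enumerate}
\end{theorem}

We will use the Sobolev inequality mostly through the following version of
De Giorgi's estimate.

\begin{lemma}\label{lem:DG}
Assume $|F|\le B$. There are $p<\infty$, $\theta\in(0,1)$ and $C$,
independent of $\ep$, with the following property. Suppose that
$-\Delta z\le\dv W+h$ on $\{z>c\}$, where $z,W$ are smooth and $h$ is
bounded. Put $N=\|W\|_p+\|h\|_p$ and $a=\|(z-c)_+\|_1$. Then
\[
\sup z\le c+C(N^{1-\theta}a^\theta+a).
\]
\end{lemma}

\begin{proof}
Choose $p$ so that $\kappa=\frac12-\frac1p-\frac1{2q}>0$. For $k\ge c$ put
$z_k=(z-k)_+$ and $A_k=\mu(z>k)$. If $A_k$ is less than a small constant
$A_*$, the Sobolev and H\"older inequalities give
$\|z_k\|_{2q}\le C\|\nabla z_k\|_2$. Testing with $z_k$ then gives
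$\|z_k\|_{2q}\le CNA_k^{1/2-1/p}$. Hence
$(l-k)A_l^{1/2q}\le CNA_k^{1/2q+\kappa}$ for $l>k$, and Stampacchia's lemma
yields $\sup z\le k+CNA_k^\kappa$. Now $A_{c+r}\le a/r$. Take
$\theta=\kappa/(1+\kappa)$ and $r=\max(2a/A_*,N^{1-\theta}a^\theta)$.
\end{proof}

The next lemma is essentially \cite[Lemma 4.2]{FL}.

\begin{lemma}\label{lem:compact}
Let $\ep_j\to0$ and $|F_j|\le B$. If $\|h_j\|_2+\|\nabla h_j\|_2\le C$, then
a subsequence of $h_j$ converges in $L^2(\Omega)$ to the pullback of a
function on $Y$.
\end{lemma}

\begin{proof}
We have $|dh_j|_\beta^2\le C|\nabla h_j|^2\tr_\beta\omega_j$, and
$\int_X\tr_\beta\omega_j\,\Omega\le C$ by cohomology. So $h_j$ is bounded in
$W^{1,1}(X,\beta)$. It is also bounded in $L^{2q}$, hence precompact in $L^2$.
If $d>0$, then $\int_{X_y}\omega_j\wedge\beta^{d-1}=\ep_jV_F$. The same
estimate on the fibers shows that the vertical differential of $h_j$ is
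$O(\ep_j^{1/2})$ in $L^1$ over compact subsets of $Y^\circ$.
\end{proof}

\section{Existence of the cscK metrics}

Put $T=C_0+1$ and let $(t,s)\in[0,T]\times[0,1]$. We begin with the
$L^\infty$-estimate. The auxiliary Monge--Amp\`ere equation is that of
Chen--Cheng \cite{CC1}, which was used for collapsing classes in \cite{GJSS}.
The comparison of $\varphi$ with $\psi$ follows an idea of Deruelle and
Di~Nezza.

\begin{lemma}\label{lem:Linfty}
There is $C_1$ such that every critical point $\varphi$ of $\cM^{t,s}_\ep$
satisfies $\cM_\ep(\varphi)\le C_1$ and $\cM_\ep^{t,s}(\varphi)\le C_1$. If
moreover $J_\ep(\varphi)\le\Lambda$, then
$\|\varphi\|_\infty+\|F\|_\infty\le C(\Lambda)$.
\end{lemma}

\begin{proof}
All potentials below have supremum zero. Solve $\MA_\ep(\rho_0)=\Omega$. Then
$\rho_0$ is uniformly bounded, so
$\cM^{t,s}_\ep(\varphi)\le\cM^{t,s}_\ep(\rho_0)\le C$. Since $J_\ep\ge0$ and
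$K_\ep\ge-C$, the first assertion follows.

Let $J_\ep(\varphi)\le\Lambda$. By \eqref{eq:MEnt} the entropy is bounded, and
so is $b=\int\sqrt{1+F^2}\,d\mu$. Solve
\[
\MA_\ep(\psi)=b^{-1}\sqrt{1+F^2}\,\mu,\qquad
\MA_\ep(\rho)=\frac{e^{-a_0\varphi/2}\Omega}{\int e^{-a_0\varphi/2}\Omega}.
\]
By Theorem~\ref{thm:uniform}, $\rho$ is uniformly bounded. Put
$\lambda=A+T+1$, $\delta=a_0/4$ and $a=\delta/\lambda$. At a minimum point of
$\varphi-a\psi-(1-a)\rho$ we have
$\omega\ge a\omega_\psi+(1-a)\omega_\rho$. The inequality
$\omega^n\ge a^n\omega_\psi^n$ bounds $|F|$ at that point. The inequality
$\omega^n\ge(1-a)^n\omega_\rho^n$ then bounds $\varphi$ below there. Hence
$\varphi\ge a\psi-C$ on $X$.

Let $H=F+\delta\psi-\lambda\varphi$. By \eqref{eq:crit} and the
arithmetic--geometric mean inequality,
\[
\Delta H\ge-C-Ce^{-F}+\delta n\bigl(b^{-1}\sqrt{1+F^2}\bigr)^{1/n}.
\]
So $F\le C$ at a maximum point of $H$. Since
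$\delta\psi-\lambda\varphi\le C$, we obtain $H\le C$, and thus
$F\le C-\delta\psi$. The densities of $\MA_\ep(\varphi)$ and $\MA_\ep(\psi)$
are therefore bounded in $L^2(\Omega)$. Hence $\varphi$ and $\psi$ are
bounded, and $F\le C$. Finally,
\[
\Delta(F+\lambda\varphi-\rho_0)\le C-\tr\omega_{\rho_0}\le C-ne^{-F/n},
\]
and the minimum principle gives $F\ge-C$.
\end{proof}

We next pass to the limit in the energies; compare \cite[Section 4]{FL} and
\cite{BJT}.

\begin{lemma}\label{lem:energy}\leavevmode
\begin{enumerate}
\item Let $\ep_j\to0$, and let $\varphi_j$ be smooth potentials with
$|F_j|\le B$. Along a subsequence, $\varphi_j\to f^*u$ in $L^1$ for some
$u\in\cH_Y$, and $f_*\mu_j\to\MA_Y(u)$ weakly. The values of $E,E^\eta,J,K$
at $\varphi_j$ converge to their values at $u$, and
$\cM_Y(u)\le\liminf\cM_{\ep_j}(\varphi_j)$.
\item For each $u\in\cH_Y$ with $\sup u=0$, there are smooth potentials
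$\psi_\ep\to f^*u$ with uniformly bounded $F$ such that
$\cM_\ep(\psi_\ep)\to\cM_Y(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $\varphi_j$ are uniformly bounded. An $L^1$ limit is $\chi$-psh, hence
constant on the fibers. As $Y$ is normal, it equals $f^*u$ for a bounded
$\chi_Y$-psh function $u$. Dropping the index $j$, put
\[
h=\varphi-f^*u,\qquad\omega'=\chi_\ep+\ddc f^*u,\qquad
T_k=V_\ep^{-1}\omega^k\wedge\omega'^{\,n-1-k}.
\]
Since $(f^*\omega_u)^{m+1}=0$, expansion in $\ep$ shows that
$\MA_\ep(f^*u)$ converges in total variation to
$f^*\omega_u^m\wedge\beta^d/(V_FV_Y)$. This measure pushes forward to
$\MA_Y(u)$. The same expansion gives $E_\ep(f^*u)\to E_Y(u)$ and
$E^\eta_\ep(f^*u)\to E^\eta_Y(u)$. By Hartogs' lemma,
$\limsup\int h\MA_\ep(f^*u)\le0$. Also $\int|h|\,d\mu\to0$. Therefore
\begin{equation}\label{eq:I}
I:=\sum_{k=0}^{n-1}\int_X\ii\partial h\wedge\db h\wedge T_k
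=\int_Xh\,(\MA_\ep(f^*u)-\mu)\longrightarrow0 .
\end{equation}
A smooth function $\zeta$ on $Y$ satisfies
$\ii\partial\zeta\wedge\db\zeta\le C\chi_Y$. Integration by parts and the
Cauchy--Schwarz inequality give
$|\int f^*\zeta\,(\mu-\MA_\ep(f^*u))|\le CI^{1/2}$. So
$f_*\mu_j\to\MA_Y(u)$, and $u\in\cH_Y$.

By concavity, $E_\ep(\varphi)-E_\ep(f^*u)$ lies between $\int h\,d\mu$ and
$\int h\,d\mu+I$. This proves the convergence of $E$, $J$ and $K$. For
$E^\eta$, use $\mu-\omega\wedge T_k=\ddc h\wedge\sum_{l>k}T_l$ and
$\chi_\ep=\omega-\ddc\varphi$. Integration by parts gives
\[
\int h^2\omega\wedge T_k\le\int h^2d\mu+CI,\qquad
\Bigl|\int h^2\ddc\varphi\wedge T_k\Bigr|\le CI^{1/2}.
\]
Hence $\int h^2\chi_\ep\wedge T_k\to0$, and
\[
|E^\eta_\ep(\varphi)-E^\eta_\ep(f^*u)|
\le A\sum_k\int|h|\,\chi_\ep\wedge T_k\longrightarrow0.
\]
Finally, relative entropy decreases under $f_*$ and is weakly lower
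semicontinuous.

(2) Choose smooth, uniformly bounded $F_\ep\to f^*F_u$ in $L^1$ with
$\int e^{F_\ep}\Omega=1$, and solve $\MA_\ep(\psi_\ep)=e^{F_\ep}\Omega$. The
entropies converge to $\Ent_Y(u)$. By (1), any limit of $\psi_\ep$ comes from
a potential with Monge--Amp\`ere measure $\MA_Y(u)$. It equals $f^*u$ by the
uniqueness of bounded solutions \cite{EGZ09}.
\end{proof}

From now on we assume that $\cM_Y$ is coercive, and we fix
\[
\Lambda=\max\{C_0+C_1,\ (C_1+C_Y)/\delta_Y+2\}.
\]

\begin{proposition}\label{prop:exist}
For all small $\ep$:
\begin{enumerate}
\item every critical point of $\cM_\ep^{t,s}$ with $J_\ep\le\Lambda$ has
$J_\ep\le\Lambda-1$;
\item the class $[\chi_\ep]$ contains a cscK metric with $J_\ep\le\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
If (1) fails along a sequence $\ep_j\to0$, Lemmas~\ref{lem:Linfty}
and~\ref{lem:energy} give $u\in\cH_Y$ with $J_Y(u)\ge\Lambda-1$ and
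$\cM_Y(u)\le C_1$. Coercivity gives $J_Y(u)\le\Lambda-2$, a contradiction.

By \eqref{eq:MEnt}, $\cM^{T,0}_\ep\ge J_\ep-C_0$. So $\cM_\ep^{T,0}$ has a
critical point, and it satisfies $J_\ep\le C_0+C_1\le\Lambda$. Consider the
set of $t\in[0,T]$ for which $\cM_\ep^{t,0}$ has a critical point with
$J_\ep\le\Lambda$. It is closed by Lemma~\ref{lem:Linfty} and
Theorem~\ref{thm:fixed}(2). It is open at each $t>0$ by (1), \eqref{eq:hess}
and the implicit function theorem. Hence it contains $0$.
\end{proof}

We call a critical point \emph{admissible} if $t=0$, $s\in[0,1]$ and
$J_\ep\le\Lambda$. Admissible potentials satisfy
\begin{equation}\label{eq:adm}
\Delta F=-\tr\eta+b,\qquad b=-R_\ep+O(s),\qquad |\varphi|+|F|\le C .
\end{equation}

\section{Uniform second-order estimate in the base direction}

The following estimate is due to Fong--Liu \cite[Section 3]{FL} when
$\eta=\chi$ and $s=0$. Their argument, which goes back to \cite{CC1}, uses the
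sign of $\eta$. We recover a sign by adding a multiple of $\varphi$ to $F$.

\begin{proposition}\label{prop:trace}
Admissible potentials satisfy $\tr\chi+|\nabla F|^2\le C$.
\end{proposition}

\begin{proof}
Put $v=1+\tr\chi$. Locally $\chi$ is the pullback of a smooth K\"ahler form
by a holomorphic map. So the Chern--Lu inequality gives
\begin{equation}\label{eq:CL}
\Delta v\ge|\nabla v|^2/v-Cv^2-\langle\chi,\ddc F\rangle .
\end{equation}
We also regard $\chi$ as a symmetric endomorphism. Since $\chi$ is closed,
\begin{equation}\label{eq:div}
\langle\chi,\ddc G\rangle=\dv(\chi\nabla G)-\langle\nabla v,\nabla G\rangle
\end{equation}
for every function $G$.

\emph{Step 1: $v$ is bounded in every $L^p$.}
Put $G=F+(A+1)\varphi$ and $v_1=\tr\chi_\ep\ge v-1$. Then $\Delta G\le C-v_1$.
Since $\ddc F=\ddc G+(A+1)(\chi_\ep-\omega)$, \eqref{eq:CL} gives
\[
\Delta\log v\ge-v^{-1}\langle\chi,\ddc G\rangle-C(1+v_1).
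\]
Let $U=\log v-aG$ with $a\ge1$. Multiplying the resulting inequality for
$\Delta U$ by $e^{pU}$ and integrating,
\[
\int e^{pU}\bigl(p|\nabla U|^2+(a-C)v_1\bigr)d\mu
\le Ca\int e^{pU}d\mu+\int\frac{e^{pU}}v\langle\chi,\ddc G\rangle d\mu .
\]
Put $P=\mathrm{Id}-\chi/v$, so that $0\le P\le\mathrm{Id}$. By
\eqref{eq:div} and $\nabla v/v=\nabla U+a\nabla G$, the last integral equals
\begin{multline*}
-\int e^{pU}\bigl(p\langle\nabla U,\nabla G\rangle+aP(\nabla G,\nabla G)
-(p-1)P(\nabla U,\nabla G)\bigr)d\mu\\
\le\int e^{pU}\Delta G\,d\mu+\frac{(p-1)^2}{4a}\int e^{pU}|\nabla U|^2d\mu .
\end{multline*}
Take $a=p+C+1$. Since $G$ is bounded and $\Delta G\le C$, we obtain
$\int v^{p+1}d\mu\le C_p\int v^pd\mu$. H\"older's inequality gives
$\|v\|_{p+1}\le C_p$.

\emph{Step 2: the gradient of $F$.}
Put $z=e^{F/2}|\nabla F|^2$. By Bochner's formula and $\Ric=-\eta-\ddc F$,
\[
e^{-F/2}\Delta z=\sum|F_{ik}+\tfrac12F_iF_k|^2+\sum|F_{i\bar k}|^2
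+2\langle\nabla\Delta F,\nabla F\rangle-\eta_{i\bar k}F_kF_{\bar i}
+\tfrac12|\nabla F|^2\Delta F .
\]
We have $|\eta|+|\Delta F|\le Cv$ and
\[
e^{F/2}\langle\nabla\Delta F,\nabla F\rangle
=\dv(e^{F/2}\Delta F\,\nabla F)-e^{F/2}(\Delta F)^2-\tfrac12z\Delta F .
\]
Thus $-\Delta z\le\dv W+h$ with $|W|+|h|\le Cv^2(1+z)$. Moreover
$\|z\|_1\le C\int|F\Delta F|\,d\mu\le C$. Step 1 and Lemma~\ref{lem:DG} give
$\sup z\le C(1+\sup z)^{1-\theta}$. So $z\le C$.

\emph{Step 3: the trace.}
By Step 2, $|\langle\nabla v,\nabla F\rangle|\le|\nabla v|^2/v+Cv$. Hence
\eqref{eq:CL} and \eqref{eq:div} give $-\Delta v\le\dv(\chi\nabla F)+Cv^2$.
Step 1 and Lemma~\ref{lem:DG} give $v\le C$.
\end{proof}

Thus smooth functions on $Y$ pull back to functions with uniformly bounded
gradient and Laplacian. We often omit $f^*$ from the notation. Let $d_0$ be
the distance on $Y$ induced by an embedding into a Euclidean space by smooth
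functions. Then $f:(X,\omega)\to(Y,d_0)$ is uniformly Lipschitz.

\section{The limit metric on the regular part}

In this section $\varphi_j$ are admissible potentials with $\ep_j\to0$,
$s_j\to0$ and $\varphi_j\to f^*u$. Put $\nu=\MA_Y(u)$. By
Proposition~\ref{prop:trace}, $\omega_u\ge C^{-1}\chi_Y$. By
Lemmas~\ref{lem:compact} and~\ref{lem:energy}, $F_j\to f^*F_u$ in every $L^p$
with $p<\infty$.

\begin{lemma}\label{lem:lip}
Let $h_j$ be uniformly bounded functions with $|\nabla h_j|\le L$.
\begin{enumerate}
\item A subsequence converges in $L^2$ to $f^*h$, where
$\ii\partial h\wedge\db h\le L^2\omega_u$ on $Y^\circ$.
\item Let $h$ be bounded and continuous on $Y^\circ$, let
$K\subset Y^\circ$ be compact, and let $\delta>0$. There is
$\delta'=\delta'(h,K,L,\delta)>0$ such that
$\limsup\|h_j-f^*h\|_2\le\delta'$ implies
$\limsup\sup_{f^{-1}(K)}|h_j-f^*h|\le\delta$.
\end{enumerate}
\end{lemma}

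\begin{proof}
We have $\ii\partial h_j\wedge\db h_j\le L^2\omega_j$, so $h_j$ is bounded in
$W^{1,2}(X,\beta)$. Since $\omega_j\to f^*\omega_u$, part (1) follows from
Lemma~\ref{lem:compact} and weak lower semicontinuity. For (2), recall that
$f$ is uniformly Lipschitz. So there is $r>0$ such that $h_j-f^*h$ oscillates
by at most $\delta/2$ on every $r$-ball centered in $f^{-1}(K)$. These balls
have measure at least $C^{-1}r^{N_0}$.
\end{proof}

In holomorphic coordinates $y^1,\dots,y^m$ on $Y^\circ$, put
$\gamma_j^{a\bar b}=y^a_i\,\overline{y^b_i}$, computed with $\omega_j$.

\begin{proposition}\label{prop:local}\leavevmode
\begin{enumerate}
\item Locally over $Y^\circ$, the covariant derivatives $y^a_{ik}$ are bounded
in $L^2(\mu_j)$, and $\gamma_j$ converges in every $L^p$, $p<\infty$, to the
inverse matrix $\gamma$ of $\omega_u$.
\item $\omega_u$ is smooth on $Y^\circ$ and satisfies \eqref{eq:twisted}.
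\item Over compact subsets of $Y^\circ$, $F_j\to f^*F_u$ uniformly and
$\omega_j\ge(1-o(1))f^*\omega_u$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $y$ be a local holomorphic function, and put $q_j=|\partial y|^2$,
which is bounded. We have
$\Delta q_j=\sum|y_{ik}|^2+R_{i\bar k}y_k\overline{y_i}$ and
\[
F_{i\bar k}y_k\overline{y_i}
=\nabla_{\bar k}(F_iy_k\overline{y_i})-F_iy_k\overline{y_{ik}} .
\]
Hence
\begin{equation}\label{eq:by}
\Delta q_j\ge\tfrac12\sum|y_{ik}|^2-\dv W-C,\qquad|W|\le C .
\end{equation}
Integrating against a cutoff function from $Y$ gives the $L^2$ bound. So
$\gamma_j$ is bounded and has locally bounded energy. By
Lemma~\ref{lem:compact}, a subsequence converges to the pullback of a locally
bounded matrix $\gamma$.

To identify $\gamma$, let $\Xi=\zeta\ii dy\wedge d\bar y$ with $\zeta$ smooth
of compact support. We use the notation of \eqref{eq:I}, and put
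$S_k=V_\ep^{-1}\omega^k\wedge\omega'^{\,n-2-k}$. Integration by parts and the
Cauchy--Schwarz inequality give
\[
\Bigl|\int\Xi\wedge\frac{\omega^{n-1}-\omega'^{\,n-1}}{V_\ep}\Bigr|
\le C\sum_k\Bigl(\int\ii\partial h\wedge\db h\wedge\chi\wedge S_k\Bigr)^{1/2}
\Bigl(\int\chi^2\wedge S_k\Bigr)^{1/2}.
\]
Since $\chi\le C\omega$, this is at most $CI^{1/2}\to0$. Expanding
$\omega'^{\,n-1}$ in $\ep$, we find
\[
\int_Y\gamma^{a\bar b}\Xi_{a\bar b}\,d\nu
=\frac m{V_Y}\int_Y\Xi\wedge\omega_u^{m-1}.
\]
Thus $\omega_u^{m-1}$ has locally bounded coefficients. As
$\omega_u\ge C^{-1}\chi_Y$, so does $\omega_u$. (If $m=1$, use
$\omega_u=V_Y\nu$.) The identity now says that $\gamma=\omega_u^{-1}$ almost
everywhere.

(2) By Lemma~\ref{lem:lip}(1), $F_u$ is locally Lipschitz on $Y^\circ$. So $u$
has locally bounded Laplacian and a positive Lipschitz Monge--Amp\`ere
density. By \cite{Wa}, $u$ is $C^{2,\alpha}$ on $Y^\circ$. Test
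\eqref{eq:adm} against $C_c^\infty(Y^\circ)$ and use (1). This gives
\begin{equation}\label{eq:base}
\Delta_{\omega_u}F_u=-\tr_{\omega_u}\eta_Y-R_Y
\end{equation}
weakly. Schauder estimates for \eqref{eq:base} and for the Monge--Amp\`ere
equation show that $u$ and $F_u$ are smooth on $Y^\circ$. Since
$\Ric(\omega_u)=\WP-\eta_Y-\ddc F_u$, \eqref{eq:base} is \eqref{eq:twisted}.

(3) The first claim follows from Lemma~\ref{lem:lip}(2). Let $\xi$ be a
cutoff function from $Y$, and put
$z=\xi(q_j-|\partial y|^2_{\omega_u})$. By \eqref{eq:by},
$-\Delta z\le\dv W'+C$ with $|W'|\le C$. Since $\|z\|_1\to0$,
Lemma~\ref{lem:DG} gives $\limsup\sup z\le0$. Applying this to finite nets of
linear functions $y$ gives $\gamma_j\le(1+o(1))\gamma$. This is the dual form
of the second claim.
\end{proof}

We also need the standard fact that $D$ has zero capacity; compare
\cite[Lemma 3.7]{So}.

\begin{lemma}\label{lem:cap}
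There are $\xi_k\in C^\infty_c(Y^\circ)$ with $0\le\xi_k\le1$, $\xi_k\to1$
almost everywhere, and $\int|\nabla\xi_k|_{\omega_u}^2d\nu\to0$.
\end{lemma}

\begin{proof}
Take a finite smooth partition of unity $\zeta_\alpha$ on $Y$. We may assume
that near the support of $\zeta_\alpha$ there is a holomorphic function
$g_\alpha\not\equiv0$ that vanishes on $D$ and has $|g_\alpha|<\frac12$. For
small $\delta>0$, the function $\ell=-\log(-\log(|g_\alpha|^2+\delta))$
satisfies $\Delta\ell\ge|\nabla\ell|^2$ on $X$. So
\[
\int\zeta_\alpha^2|\nabla\ell|^2d\mu_j
\le4\int|\nabla\zeta_\alpha|^2d\mu_j\le C .
\]
Let $j\to\infty$ and then $\delta\to0$. The function
$\ell_\alpha=-\log(-\log|g_\alpha|^2)$ satisfies
$\int\zeta_\alpha^2|\nabla\ell_\alpha|^2d\nu\le C$. Take
$\xi_k=\sum\zeta_\alpha\kappa(\ell_\alpha+k)$, where $\kappa$ increases
smoothly from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$.
\end{proof}

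\section{Uniqueness of the limit}

The key to this section is the following uniform spectral gap.

\begin{proposition}\label{prop:gap}
There are $c,s_0>0$ such that, for all small $\ep$, every admissible
potential with $s\le s_0$ satisfies
\[
\int_X|\cD w|^2d\mu\ge c\int_Xw^2d\mu
\qquad\text{for all real $w$ with }\int_Xw\,d\mu=0 .
\]
\end{proposition}

\begin{proof}
Suppose not. Then there is a sequence as in Section 5, together with
functions $w_j$ of mean zero, such that $\|w_j\|_2=1$ and
$\|\cD w_j\|_2\to0$.

\emph{Step 1: compactness.}
For any real $w$,
\[
\|\Delta w\|_2^2=\|\cD w\|_2^2+\int R_{i\bar k}w_kw_{\bar i}\,d\mu,\qquad
\int F_{i\bar k}w_kw_{\bar i}\,d\mu
=-\int F_i(w_{\bar i}\Delta w+w_kw_{\bar i\bar k})\,d\mu .
\]
By Proposition~\ref{prop:trace} and
$\|\nabla w\|_2^2\le\|w\|_2\|\Delta w\|_2$, the norms $\|\nabla w_j\|_2$ and
$\|\Delta w_j\|_2$ are bounded. So along a subsequence $w_j\to f^*w$ in
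$L^2$, where $w\in L^2(\nu_0)$ is real and nonconstant.

\emph{Step 2: a vector field on $Y$.}
For a holomorphic function $y$ on an open set $U\subset Y$, put
$V_j(y)=y_i(w_j)_{\bar i}$. Locally over $U$, this is bounded in $L^2$, and
$|\db V_j(y)|\le C|\cD w_j|$. As in Lemma~\ref{lem:compact},
$\db V_j(y)\to0$ in $L^1_{\rm loc}$ with respect to $\beta$. Pass to a
subsequence along which $V_j(y)$ converges weakly for the coordinates $y$ of
finitely many local embeddings that cover $Y$. The limits are holomorphic on
$f^{-1}(U)$, so they descend to $U$. They define a derivation $V$ of
$\mathcal O_Y$. For $\zeta\in C_c^\infty(Y^\circ)$ supported in a chart,
\[
\int\zeta\,V_j(y^a)\,d\mu_j=-\int w_j\gamma_j^{a\bar b}\zeta_{\bar b}\,d\mu_j .
\]
Proposition~\ref{prop:local} shows that $V^a=\gamma^{a\bar b}w_{\bar b}$ on
$Y^\circ$. In particular $V\ne0$.

Locally write $\chi_Y=\ddc a$, and put $\Phi=a+u$. Then $w-V\Phi$ is
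holomorphic on $Y^\circ$. It is locally square integrable on $Y_{\rm reg}$,
because bounded psh functions lie in $W^{1,2}_{\rm loc}$. So it extends
holomorphically to $Y_{\rm reg}$, and to $Y$ by normality. Therefore
\begin{equation}\label{eq:ham}
\vartheta:=w-Vu\ \text{ is smooth on }Y,\qquad
\vartheta-Va\ \text{ is holomorphic}.
\end{equation}

\emph{Step 3: the divergence of $V$.}
The functions $\psi_j=\Delta w_j-F_i(w_j)_{\bar i}$ are bounded in $L^2$.
Let $\psi\in L^2(\nu_0)$ be the fiber average, with respect to $\Omega$, of a
weak limit. For every smooth $\zeta$ on $Y$ we have
$\int\zeta\psi_j\Omega=-\int\zeta_i(w_j)_{\bar i}\Omega$. Hence
\begin{equation}\label{eq:flux}
\int_YV(\zeta)\,d\nu_0=-\int_Y\zeta\psi\,d\nu_0 .
\end{equation}
The Ricci identity and $\Ric+\ddc F=-\eta$ give
\[
(\psi_j)_{\bar l}=\nabla_i(w_j)_{\bar i\bar l}-F_i(w_j)_{\bar i\bar l}
+\eta_{i\bar l}(w_j)_{\bar i}.
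\]
Multiply by $\zeta y^a_l$ with $\zeta\in C^\infty_c(Y^\circ)$, and integrate
by parts. The terms containing $\cD w_j$ tend to zero, since $y^a_{il}$ is
bounded in $L^2$. In the limit,
\[
-\int\psi\,\zeta_{\bar c}\gamma^{a\bar c}d\nu
=\int\zeta\,(\eta_Y)_{b\bar c}V^b\gamma^{a\bar c}d\nu .
\]
If $\eta_Y=\ddc\rho$ locally, this says that $\psi-V\rho$ is holomorphic on
$Y^\circ$. It lies in $L^2(\nu_0)$, so it extends across $D$. Thus $\psi$ is
smooth on $Y$.

\emph{Step 4: the flow.}
Since $Y$ is compact, $V+\bar V$ generates automorphisms $\sigma_\tau$ of
$Y$, $\tau\in\R$ \cite{Ka}. Put
\[
\rho_\tau=2\int_0^\tau\sigma_r^*\Rea\vartheta\,dr,\qquad
g_\tau=2\int_0^\tau\sigma_r^*\Rea\psi\,dr .
\]
By \eqref{eq:ham} and Step 3,
\[
\sigma_\tau^*\chi_Y=\chi_Y+\ddc\rho_\tau,\qquad
\sigma_\tau^*\eta_Y=\eta_Y+\ddc g_\tau,\qquad
\sigma_\tau^*\nu_0=e^{g_\tau}\nu_0 .
\]
So $u'\mapsto\sigma_\tau^*u'+\rho_\tau$ is an action of $\R$ on $\cH_Y$.
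Replacing $(\nu_0,\eta_Y)$ by $(e^g\nu_0,\eta_Y+\ddc g)$ changes $\cM_Y$ only
by a constant. Hence the action preserves differences of values of $E_Y$ and
of $\cM_Y$. Put $u_\tau=\sigma_\tau^*u+\rho_\tau$. It follows that
$E_Y(u_\tau)-E_Y(u)$ and $\cM_Y(u_\tau)-\cM_Y(u)$ are additive in $\tau$. The
first is locally bounded, hence linear. The second is bounded below, hence
zero. By coercivity, $J_Y(u_\tau)$ is bounded.

On the other hand, \eqref{eq:ham} gives, as distributions on
$Y_{\rm reg}\times\R$,
\[
\partial_\tau u_\tau=2\sigma_\tau^*w,\qquad
\partial^2_\tau u_\tau=4\sigma_\tau^*\bigl(\Phi_{a\bar b}V^a\bar V^b\bigr)\ge0 .
\]
The last expression is not identically zero. So
$V_Y^{-1}\int u_\tau\chi_Y^m-E_Y(u_\tau)$ is convex and not affine in $\tau$,
and is therefore unbounded above. By Aubin's inequality it is at most
$mJ_Y(u_\tau)$. This is a contradiction.
\end{proof}

Proposition~\ref{prop:gap} and Theorem~\ref{thm:fixed}(4) show that the cscK
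metric of Proposition~\ref{prop:exist} is unique in its class. This proves
Theorem~\ref{thm:main}(1). Denote its potential by $\varphi_\ep$.

For $s>0$, strict convexity of $K_\ep$ gives uniqueness of the limit. This is
the device of \cite{BB}, and we check that it is uniform in $\ep$.

\begin{lemma}\label{lem:strict}
Fix $s\in(0,1]$. Let $\varphi_j$ be admissible critical points of
$\cM^{0,s}_{\ep_j}$, with $\ep_j\to0$ and $\varphi_j\to f^*u$. Then $u$ is
the unique minimizer of $\cM_Y+sK_Y$, up to a constant.
\end{lemma}

\begin{proof}
Let $u'\in\cH_Y$ with $\sup u'=0$, and let $\psi_j\to f^*u'$ be given by
Lemma~\ref{lem:energy}(2). Let $\phi^\tau$, $0\le\tau\le1$, be the geodesic
from $\varphi_j$ to $\psi_j$. Put
\[
G_j=\int_X\Bigl(\frac{\phi^0+\phi^1}2-\phi^{1/2}\Bigr)\Omega'
=\frac12\int_0^1\min(\tau,1-\tau)\int_X\ddot\phi^\tau\,\Omega'\,d\tau\ge0 .
\]
By Theorem~\ref{thm:fixed}(1),
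$2sG_j\le\cM^{0,s}_{\ep_j}(\psi_j)-\cM^{0,s}_{\ep_j}(\varphi_j)$. By
Lemma~\ref{lem:energy},
\[
2s\limsup G_j\le(\cM_Y+sK_Y)(u')-(\cM_Y+sK_Y)(u).
\]
So $u$ is a minimizer. If $u'$ is another one, then $G_j\to0$.

Plurisubharmonicity in space and time gives
$|d\dot\phi^\tau|_\beta^2\le C\ddot\phi^\tau\tr_\beta\omega_{\phi^\tau}$ almost
everywhere. The integral of $\tr_\beta\omega_{\phi^\tau}$ is bounded by
cohomology. Hence
\[
\|d(\phi^{1-\delta}-\phi^\delta)\|_{L^1(X,\beta)}\le C(G_j/\delta)^{1/2}
\longrightarrow0
\]
for each $\delta\in(0,\frac12)$. Also
$|\dot\phi^\tau|\le\|\psi_j-\varphi_j\|_\infty\le C$. By the Poincar\'e
inequality, $f^*(u'-u)$ is within $C\delta$ of a constant in $L^1$. Let
$\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(2)} and \textup{(3)}]
By Propositions~\ref{prop:exist}(1) and~\ref{prop:gap},
Theorem~\ref{thm:fixed}(2) and the implicit function theorem, $\varphi_\ep$
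extends to a path $\varphi_{\ep,s}$, $0\le s\le s_0$, of admissible critical
points. Modulo constants the path is differentiable. Let $w$ be its
derivative, normalized to have mean zero. Differentiating \eqref{eq:crit}
gives $Q(w)=\int w\,(\mu-\Omega')\le C\|w\|_2$. So $\|w\|_2\le C$ by
Proposition~\ref{prop:gap}, and
\[
\inf_{c\in\R}\|\varphi_{\ep,s}-\varphi_\ep-c\|_{L^2(\Omega)}\le Cs .
\]
For fixed $s>0$, Lemma~\ref{lem:strict} shows that $\varphi_{\ep,s}$ converges
as $\ep\to0$ to the pullback of the minimizer $u_s$ of $\cM_Y+sK_Y$.
Therefore the whole family $\varphi_\ep$ converges to some $f^*u$, and
$u_s\to u$ in $L^2(\nu_0)$ as $s\to0$. By Lemma~\ref{lem:energy}, $u$
minimizes $\cM_Y$. Proposition~\ref{prop:local} gives all the assertions
except the uniqueness of the minimizer.

Let $u'$ be another minimizer, normalized by $E_Y(u')=E_Y(u)$. The minimizing
property of $u_s$ gives $K_Y(u_s)\le K_Y(u')$. By concavity,
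$E_Y(u_s)\le E_Y(u)+\int(u_s-u)\MA_Y(u)$. Letting $s\to0$, we obtain
$K_Y(u)\le K_Y(u')$, that is, $\int f^*(u'-u)\,\Omega'\ge0$. The cscK metrics,
and hence $u$, do not depend on the choice of $\Omega'$. So this holds for
every $\Omega'$, and $u'\ge u$. Finally,
\[
0=E_Y(u')-E_Y(u)\ge\int(u'-u)\MA_Y(u'),
\]
and $\MA_Y(u')\ge C^{-1}\nu_0$. Hence $u'=u$.
\end{proof}

\section{Gromov--Hausdorff convergence}

From now on we work with the cscK metrics $\omega_\ep$ and their limit
$\omega_Y$. Write $d_\ep=d_{\omega_\ep}$. Let $d_Y$ be the length distance of
$(Y^\circ,\omega_Y)$, and let $Z$ be its metric completion. The main step is
the following analogue of the lifting lemma in \cite[Section 8]{FL}.

\begin{lemma}\label{lem:lift}
Let $h$ be bounded and $1$-Lipschitz on $(Y^\circ,d_Y)$, and let $\delta>0$.
There are smooth, uniformly bounded functions $H_\ep$ on $X$ with
\[
\limsup_{\ep\to0}\|H_\ep-f^*h\|_2\le\delta,\qquad
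\limsup_{\ep\to0}\|\nabla H_\ep\|_\infty\le1+\delta .
\]
\end{lemma}

\begin{proof}
Let $B=\|h\|_\infty+1$ and $\sigma\in(0,1)$. By Lemma~\ref{lem:cap} and
smoothing, there is $g\in C_c^\infty(Y^\circ)$ with
\[
|g|\le B,\qquad\|g-h\|_{L^2(\nu)}\le\sigma,\qquad
\int_Y(|\nabla g|^2_{\omega_Y}-1)_+d\nu\le\sigma .
\]
By Proposition~\ref{prop:local}(1), $f^*g$ satisfies the same bounds on
$(X,\omega_\ep)$ up to $o(1)$. For $\lambda\ge1$, solve
$(\lambda-\Delta)H=\lambda g$ on $X$. Then $|H|\le B$ and
$|\Delta H|\le2\lambda B$. Testing with $H-g$ gives
\begin{equation}\label{eq:H}
\|\nabla H\|_2^2\le\|\nabla g\|_2^2\le3,\qquad\|H-g\|_2^2\le1/\lambda
\end{equation}
for small $\ep$. Put $w=|\nabla H|^2$. In Bochner's formula for $w$, write
\[
F_{i\bar k}H_kH_{\bar i}=\nabla_{\bar k}(F_iH_kH_{\bar i})
-F_i(H_{\bar i}\Delta H+H_kH_{\bar i\bar k}),
\]
and absorb the second derivatives of $H$ into the Hessian terms. This gives
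\begin{equation}\label{eq:w}
\Delta w\ge2\lambda w-2\lambda\langle\nabla g,\nabla H\rangle-Cw-\dv W,
\qquad|W|\le Cw,
\end{equation}
where $C$ does not depend on $\lambda$ or $g$. We use \eqref{eq:w} in two
ways.

First, $\langle\nabla g,\nabla H\rangle=\dv(g\nabla H)-g\Delta H$. So
$-\Delta w\le\dv W'+h'$ with $|W'|+|h'|\le C_\lambda(1+w)$. Here $C_\lambda$
depends on $\lambda$ and $B$, but not otherwise on $g$. Put $L=\sup w$. By
Lemma~\ref{lem:DG} and \eqref{eq:H}, $L\le C_\lambda(1+L)^{1-\theta}$, so
$L\le C_\lambda$. A second application gives
\begin{equation}\label{eq:sup}
L\le c+C_\lambda\|(w-c)_+\|_1^\theta\qquad\text{for every }c\ge0 .
\end{equation}

Second, \eqref{eq:w} gives
$(\lambda-\Delta)w\le\lambda|\nabla g|^2+Cw+\dv W$. By the maximum principle,
$w\le1+w_1+w_2$, where
\[
(\lambda-\Delta)w_1=\lambda(|\nabla g|^2-1)_+,\qquad
(\lambda-\Delta)w_2=Cw+\dv W .
\]
We have $w_1\ge0$ and $\|w_1\|_1\le\sigma+o(1)$. Testing the second equation
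with $w_2$ gives $\|w_2\|_2\le CL\lambda^{-1/2}$. On $\{w_2>0\}$ we have
$-\Delta w_2\le Cw+\dv W$. So Lemma~\ref{lem:DG} gives
$w_2\le CL\lambda^{-\theta/2}$, with $C$ independent of $\lambda$. Taking
$c=1+CL\lambda^{-\theta/2}$ in \eqref{eq:sup}, we obtain
\[
L\le1+CL\lambda^{-\theta/2}+C_\lambda(\sigma+o(1))^\theta .
\]
Choose $\lambda$ large and then $\sigma$ small, and take $H_\ep=H$.
\end{proof}

\begin{proposition}\label{prop:GH}\leavevmode
\begin{enumerate}
\item For each compact $K\subset Y^\circ$,
$\sup_{x,x'\in f^{-1}(K)}|d_\ep(x,x')-d_Y(f(x),f(x'))|\to0$.
\item For each $\delta>0$, there is a compact $K\subset Y^\circ$ such that
$f^{-1}(K)$ is $\delta$-dense in $(X,d_\ep)$ for all small $\ep$.
\item $Z$ is compact, and the inclusion $Y^\circ\to Y$ extends to a continuous
surjection $\pi:Z\to Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\ep_j\to0$ and $x_j,x_j'\in f^{-1}(K)$, with $f(x_j)\to y$ and
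$f(x_j')\to y'$. By Lemma~\ref{lem:lip}, a subsequence of
$d_{\ep_j}(x_j,\cdot)$ converges uniformly on $f^{-1}(K)$ to the pullback of a
function that is $1$-Lipschitz for $d_Y$. Hence
$\limsup d_{\ep_j}(x_j,x_j')\le d_Y(y,y')$.

For the reverse inequality, apply Lemma~\ref{lem:lift} to
$h=\min(d_Y(y,\cdot),d_Y(y,y'))$. We have
\[
(1+\delta+o(1))\,d_{\ep_j}(x_j,x_j')\ge H_{\ep_j}(x_j')-H_{\ep_j}(x_j).
\]
By Lemma~\ref{lem:lip}(2), the right side is as close as we wish to
$d_Y(y,y')$, if $\delta$ is small and $j$ is large.

(2) Choose $K$ so that $\mu_\ep(X\setminus f^{-1}(K))\le C\nu_0(Y\setminus K)$
is smaller than the lower bound for the measure of $\delta$-balls.

(3) Let $K$ be as in (2), and let $y\in Y^\circ$. Applying (1) to
$K\cup\{y\}$ gives $d_Y(y,K)\le\delta$. So $(Y^\circ,d_Y)$ is totally bounded.
Since $\omega_Y\ge C^{-1}\chi_Y$, we have $d_0\le Cd_Y$, and $\pi$ exists. Its
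image is compact and dense.
\end{proof}

Thus $(X,d_\ep)\to Z$ in the Gromov--Hausdorff topology. It remains to show
that $\pi$ is injective.

\section{The limit is homeomorphic to the base}

The map $\pi$ is injective over $Y^\circ$, so fix $y_0\in D$. Choose a small
connected Stein neighborhood $U$ of $y_0$, with a local embedding
$y=(y^1,\dots,y^N)$ centered at $y_0$. On $U$ write $\omega_Y=\ddc\Phi$,
where $\Phi$ is psh, $|\Phi|\le B$, and $\Phi(y_0)=0$. We do not assume that
$\Phi$ is continuous. Let $U'\subset U\cap Y^\circ$ be the complement of the
zero set of a nonzero holomorphic function vanishing on $D\cap U$. It is a
Stein manifold. By \eqref{eq:WP}, for all large $k$,
\begin{equation}\label{eq:curv}
k\omega_Y+\Ric(\nu_0)\ge\tfrac k2\,\omega_Y\quad\text{on }U' .
\end{equation}
We regard functions on $U'$ as $(m,0)$-forms with values in $-K_{U'}$, with
metric $e^{-k\Phi}\nu_0$. The left side of \eqref{eq:curv} is the curvature of
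this metric. Put $\|g\|_{(k)}^2=\int_U|g|^2e^{-k\Phi}d\nu_0$.

We start with a lemma in one variable.

\begin{lemma}\label{lem:circle}
Let $v$ be subharmonic near the closed unit disc, with $|v|\le B$ and
$v(0)=0$. If $Bk\ge1$ and $r\le e^{-4Bk}$, then the average of $e^{-kv}$ over
$\{|z|=r\}$ is bounded by an absolute constant.
\end{lemma}

\begin{proof}
Put $R=e^{-2Bk}$, and let $\mathfrak m$ be the Riesz measure of $v$ restricted
to $\{|w|<R\}$. By Jensen's formula, its mass is at most
$B/\log(1/R)=1/(2k)$. The Poisson--Jensen formula on $\{|z|<R\}$ gives
\[
v(z)=H(z)-H(0)+\int\log\frac{|z-w|}{|w|}\,d\mathfrak m(w)
-\int\log\Bigl|1-\frac{z\bar w}{R^2}\Bigr|\,d\mathfrak m(w),
\]
where $H$ is harmonic and $|H|\le B$. For $|z|=r\le R^2$, the difference
$H(z)-H(0)$ is $O(BR)=O(1/k)$, and the last integral is $O(1/k)$. By
convexity of the exponential, $e^{-kv(z)}$ is at most a constant times the
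$\mathfrak m$-average of $\max(1,|w|/|z-w|)^{1/2}$. The average of this
function over $\{|z|=r\}$ is bounded independently of $w$ and $r$.
\end{proof}

The next proposition is an extension theorem from a log canonical center,
with a loss that is polynomial in $k$.

\begin{proposition}\label{prop:bergman}
For all large $k$ there is a holomorphic function $g$ on $U$ with $g(y_0)=1$
and $\|g\|_{(k)}^2\le Ck^{n+3}$.
\end{proposition}

\begin{proof}
Take a log resolution $X'\to X$ of the ideal generated by the $f^*y^a$. Cover
the preimage of $y_0$ by finitely many coordinate polydiscs in which
\[
|y|^2\asymp\prod|z_i|^{2b_i},\qquad
\Omega\asymp\prod|z_i|^{2a_i}\,d\lambda(z).
\]
Here $d\lambda$ is Lebesgue measure. Let $c$ be the minimum of $(a_i+1)/b_i$
over the divisors with $b_i>0$. Put $\psi=c\log|y|^2-C$, with $C$ chosen so
that $\psi\le-1$. Then $e^{-\psi}$ is not $\nu_0$-integrable near $y_0$,
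while $e^{-\psi/2}$ is integrable on $U$.

Let $t=C_2k$ with $C_2$ large, and put $S=\{-t-1\le\psi\le-t\}$. We claim that
\begin{equation}\label{eq:shell}
\int_Se^{-k\Phi-\psi}d\nu_0\le Ct^n .
\end{equation}
In each polydisc, the preimage of $S$ lies in the rotation invariant set
\[
S'=\Bigl\{\Bigl|c\sum b_i\log|z_i|^2+t\Bigr|\le C\Bigr\}.
\]
On $S'$, every index with $b_i>0$ satisfies $|z_i|\ge e^{-Ct}$, and at least
one of them satisfies $|z_i|\le e^{-t/C}\le e^{-4Bk}$. For such an index, the
divisor $\{z_i=0\}$ maps to $y_0$, so $\Phi$ vanishes on it. Integrate first
over the argument of $z_i$, using Lemma~\ref{lem:circle}. The integral in
\eqref{eq:shell} is then bounded by a sum of terms
$C\int_{S'}\prod|z_i|^{2a_i-2cb_i}d\lambda$. Each exponent is at least $-2$,
so \eqref{eq:shell} follows.

Let $\kappa$ decrease smoothly from $1$ on $(-\infty,-1]$ to $0$ on
$[0,\infty)$. We apply H\"ormander's estimate \cite[Chapter VIII]{De} on $U'$
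with the additional weight $\psi-\log(-\psi)$. By \eqref{eq:curv}, the
curvature is positive and dominates
$\ii\partial\psi\wedge\db\psi/\psi^2$. We obtain $v$ with
$\db v=\db\kappa(\psi+t)$ and
\[
\int_{U'}|v|^2(-\psi)e^{-k\Phi-\psi}d\nu_0
\le Ct^3\int_Se^{-k\Phi-\psi}d\nu_0\le Ct^{n+3}.
\]
Also $\|\kappa(\psi+t)\|^2_{(k)}\le Ce^{Bk-t/2}\le C$. So
$g=\kappa(\psi+t)-v$ extends holomorphically to $U$ and has the required
norm. Near $y_0$ we have $v=1-g$. Since $e^{-\psi}$ is not integrable there,
$g(y_0)=1$.
\end{proof}

We also need a weighted estimate of Agmon type; compare \cite{Del}.

\begin{lemma}\label{lem:agmon}
Let $\sigma$ be a bounded Lipschitz function on $U'$ with
$|\nabla\sigma|_{\omega_Y}^2\le k/16$. Let $\alpha$ be a $\db$-closed
$(0,1)$-form for which the right side below is finite. Then there is $v$ with
$\db v=\alpha$ and
\[
\int_{U'}|v|^2e^{2\sigma-k\Phi}d\nu_0
\le\frac8k\int_{U'}|\alpha|_{\omega_Y}^2e^{2\sigma-k\Phi}d\nu_0 .
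\]
\end{lemma}

\begin{proof}
Let $\rho\ge0$ be the squared norm of a proper holomorphic embedding of $U'$
in a complex vector space. For $\delta>0$, use the complete metric
$\omega_Y+\delta\ddc\rho$ and the weight $k(\Phi+\delta\rho)$. By
\eqref{eq:curv} and the Bochner--Kodaira inequality,
$\|\db b\|^2+\|\db^*b\|^2\ge\frac k2\|b\|^2$ on $(m,1)$-forms. The operator
$P=e^\sigma\db e^{-\sigma}$ satisfies $P^2=0$, and it differs from $\db$ by an
operator of norm at most $\sqrt k/4$. Hence
$\|Pb\|^2+\|P^*b\|^2\ge\frac k8\|b\|^2$. By duality, $Pv'=e^\sigma\alpha$ has
a solution with $\|v'\|^2\le\frac8k\|e^\sigma\alpha\|^2$. The right side is
bounded by the right side in the statement. Put $v=e^{-\sigma}v'$, and take a
weak limit as $\delta\to0$.
\end{proof}

\begin{proposition}\label{prop:homeo}
The map $\pi:Z\to Y$ is a homeomorphism.
\end{proposition}

\begin{proof}
Suppose that $z\ne z'$ both lie over $y_0$. Choose $r<d_Y(z,z')/10$ so small
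that $B(z,5r)$ and $B(z',5r)$ map into a compact subset of $U$.

Let $g$ be any holomorphic function on $U$. The function
$q=|g|^2e^{-k\Phi}$ is bounded on these balls, and $\Delta q\ge-km\,q$ on
$Y^\circ$. By Proposition~\ref{prop:local}(1), the Sobolev inequality of
Theorem~\ref{thm:uniform} passes to $C_c^\infty(Y^\circ)$. Since $q$ is
bounded, the cutoffs of Lemma~\ref{lem:cap} can be inserted at each step of
Moser's iteration without changing the constants. We obtain
\[
\sup_{B(z,r/2)\cap Y^\circ}q\le Ck^{N_1}\int_{B(z,r)}q\,d\nu_0,
\]
where $C$ and $N_1$ do not depend on $k$ or $g$. As $\Phi$ is upper
semicontinuous and $\Phi(y_0)=0$, the lower limit of $q$ at $z$ is at least
$|g(y_0)|^2$. Thus
\begin{equation}\label{eq:mean}
|g(y_0)|^2\le Ck^{N_1}\int_{B(z,r)}|g|^2e^{-k\Phi}d\nu_0,
\end{equation}
and the same holds with $z'$ in place of $z$.

Now take $g$ from Proposition~\ref{prop:bergman}. Choose $1/r$-Lipschitz
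functions $\xi,\zeta:Z\to[0,1]$ as follows. The function $\xi$ equals $1$ on
$B(z,3r)$ and vanishes outside $B(z,4r)$. The function $\zeta$ equals $1$ on
$B(z,r)\cup B(z',r)$ and vanishes outside $B(z,2r)\cup B(z',2r)$. Apply
Lemma~\ref{lem:agmon} with $\alpha=g\,\db\xi$ and $\sigma=r\sqrt k\,\zeta/4$.
Since $\sigma=0$ on the support of $\alpha$, the solution $v$ has
$\|v\|_{(k)}<\infty$ and
\[
\int_{B(z,r)\cup B(z',r)}|v|^2e^{-k\Phi}d\nu_0\le Ck^{n+3}e^{-r\sqrt k/2}.
\]
The function $g'=\xi g-v$ is holomorphic on $U'$ and square integrable, so it
extends to $U$. We have $g-g'=v$ on $B(z,r)$, and $g'=-v$ on $B(z',r)$. Apply
\eqref{eq:mean} to $g-g'$ at $z$ and to $g'$ at $z'$:
\[
|1-g'(y_0)|^2+|g'(y_0)|^2\le Ck^{N_1+n+3}e^{-r\sqrt k/2}.
\]
This is false for large $k$. So $\pi$ is a continuous bijection between
compact Hausdorff spaces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(4)}]
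Identify $Z$ with $Y$ by Proposition~\ref{prop:homeo}. The identity map
$(Y,d_0)\to(Y,d_Y)$ has a modulus of continuity $\varpi$. Given $\delta>0$,
choose $K$ as in Proposition~\ref{prop:GH}(2). Each $x\in X$ is within
$d_\ep$-distance $\delta$ of some $x_1\in f^{-1}(K)$. Since $f$ is uniformly
Lipschitz for $d_0$, we have $d_Y(f(x),f(x_1))\le\varpi(C\delta)$. By
Proposition~\ref{prop:GH}(1),
\[
\limsup_{\ep\to0}\sup_{x,x'\in X}|d_\ep(x,x')-d_Y(f(x),f(x'))|
\le2\delta+2\varpi(C\delta).
\]
Let $\delta\to0$.
\end{proof}

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:KE}]
When $\eta_Y=\lambda\chi_Y$, we have $\cM_Y=\Ent_Y+\lambda J_Y$. This is
coercive if $\lambda>-\delta(Y)$. For $\sup u=0$,
Theorem~\ref{thm:uniform}(1) and Jensen's inequality give
\[
\Ent_Y(u)\ge-a_0\int u\MA_Y(u)-C\ge a_0J_Y(u)-C .
\]
So $\delta(Y)>0$, and every $\lambda\ge0$ is allowed. For the minimizer $u$,
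equation \eqref{eq:base} says that the bounded function $G=F_u-\lambda u$ is
harmonic on $Y^\circ$. By Lemma~\ref{lem:cap},
\[
\int\xi_k^2|\nabla G|^2d\nu\le4\|G\|_\infty^2\int|\nabla\xi_k|^2d\nu
\longrightarrow0 .
\]
So $G$ is constant, and $\Ric(\omega_Y)=\WP-\lambda\omega_Y$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curve}]
Put $e=\frac1{2\pi}\int_Y\chi_Y$. In a coordinate $z$ centered at any point of
$Y$, the density of $\nu_0$ is $O(|z|^{2c-2}|\log|z||^n)$; this follows from
the asymptotics of fiber integrals in \cite{BJ}. Green's formula and Jensen's
inequality then give $\int e^{-au/e}d\nu_0\le C_a$ for all $0<a<c$ and all
$u\in\PSH(Y,\chi_Y)$ with $\sup u=0$. In dimension one,
$-\int u\MA_Y(u)\ge2J_Y(u)$. Hence $\Ent_Y\ge(2a/e)J_Y-C_a$. Since $\eta_Y$ is
cohomologous to $(\deg\eta_Y/e)\chi_Y$, we have
$\cM_Y=\Ent_Y+(\deg\eta_Y/e)J_Y+O(1)$. So $\cM_Y$ is coercive if
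$2c+\deg\eta_Y>0$.
\end{proof}

For a relatively minimal rational elliptic surface with reduced fibers,
$\deg\eta_Y=-1$. The fibers of Kodaira types $I_k,II,III,IV$ have thresholds
$1,\frac56,\frac34,\frac23$, so Corollary~\ref{cor:curve} applies.

\end{document}
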